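# De Rham–Betti Groups of Abelian Varieties and Hecke Correspondences

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** The de Rham–Betti conjecture, a consequence of Grothendieck's period conjecture, predicts that the de Rham–Betti group of an abelian variety over $\overline{\mathbb Q}$ is its Mumford–Tate group. We prove that the two groups have the same derived group for all ball types, all orthogonal types except $B_2$, and some further Shimura types. The full conjecture follows for these types when the abelianization of the Mumford–Tate group splits over an abelian field. The main tool is a new transcendence theorem: de Rham–Betti isomorphisms between semisimple Lie algebras attached to abelian varieties respect Hodge structures. Its proof applies the Schneider–Lang method to a Hecke correspondence whose level has many prime factors.

**Contents**

1. Introduction
2. Complements on de Rham frames
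3. A Schwarz lemma for real points
4. Algebraic points on a Hecke correspondence
5. The proof of Theorem 1.3.1
6. Irreducible subgroups
7. The proof of the Main Theorem

## 1. Introduction

Let $\overline{\mathbb Q}$ be the algebraic closure of $\mathbb Q$ in $\mathbb C$. Number fields are taken inside $\overline{\mathbb Q}$.

**1.1. The conjecture.** A *de Rham–Betti structure* is a finite dimensional $\mathbb Q$-vector space $W$ with a $\overline{\mathbb Q}$-structure $W^{\rm dR}$ on $W_{\mathbb C}$. A $\mathbb Q$-linear map is a *de Rham–Betti map* if its complexification respects the $\overline{\mathbb Q}$-structures. These objects form a neutral Tannakian category [An1, Ch. 7].

Let $A$ be an abelian variety over $\overline{\mathbb Q}$ and let $V_A:=H_1(A(\mathbb C),\mathbb Q)$. Algebraic de Rham homology makes $V_A$ a de Rham–Betti structure. Its Tannakian group $D_A\subseteq{\rm GL}(V_A)$ is the *de Rham–Betti group* of $A$. Let $M_A$ be the Mumford–Tate group. The period conjecture implies the following statement (see [An1, Sect. 7.5], [BC], [KSV]).

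**1.1.1. Conjecture.** *We have $D_A=M_A$.*

In particular, a rational class in $H^{2i}(A^n,\mathbb Q(i))$ that lies in algebraic de Rham cohomology over $\overline{\mathbb Q}$ should be a Hodge class. We use two known theorems throughout.

**1.1.2. Theorem (Deligne [De2]).** *Hodge classes on abelian varieties are absolute Hodge. Hence $D_A\subseteq M_A$. Moreover, for a model of $A$ over a large enough number field, the Galois group acts on $V_A\otimes\mathbb A_f$ through $M_A(\mathbb A_f)$.*

**1.1.3. Theorem (Wüstholz, André, Bost–Charles, Kreutz–Shen–Vial).** *The group $D_A$ is connected and reductive. It has the same commutant in ${\rm End}(V_A)$ as $M_A$.*

Connectedness is proved in [KSV]. The rest comes from the analytic subgroup theorem [Wu]; see [An1, Sect. 7.5.3], [BC], and [KSV].

**1.2. Conventions and notations.** The superscripts der, ad, and ab denote the derived group, the adjoint group, and the abelianization. The absolute logarithmic height is $h$. The closed polydisc of radius $r$ about $0$ is $\Delta(r)$.

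Each $\mathbb Q$-simple factor of the adjoint Shimura datum of $A$ has one of the types $A_n$, $B_n$, $C_n$, $D_n^{\mathbb H}$, $D_n^{\mathbb R}$ of [De1]. A factor of type $A_n$ is of *ball type* if all its non-compact real simple factors are isomorphic to ${\rm PU}(n,1)$.

Let $\psi$ be a polarization of $A$. A *Hodge Lie algebra* of $(A,\psi)$ is a semisimple Lie subalgebra of $\mathfrak{sp}(V_A,\psi)$ that is a Hodge substructure of ${\rm End}(V_A)$. It is a de Rham–Betti substructure by Theorem 1.1.2.

**1.3. Our results.** The basic one has no restriction on Shimura types.

**1.3.1. Theorem.** *Let $\mathfrak g_1$ and $\mathfrak g_2$ be Hodge Lie algebras of two polarized abelian varieties over $\overline{\mathbb Q}$. Every de Rham–Betti isomorphism of Lie algebras $\theta:\mathfrak g_1\to\mathfrak g_2$ is an isomorphism of Hodge structures.*

**1.3.2. Main Theorem.** *Suppose that every simple factor of the adjoint Shimura datum of $A$ belongs to this list:*

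**(a)** *type $A_n$, with $n+1$ a prime or $4$;*

**(b)** *ball type;*

**(c)** *type $B_n$, with $n\ge3$;*

**(d)** *type $D_n^{\mathbb R}$, with $n\ge5$;*

**(e)** *type $D_4^{\mathbb R}$ or $D_4^{\mathbb H}$.*

*Then $D_A^{\rm der}=M_A^{\rm der}$. If moreover $M_A^{\rm ab}$ splits over an abelian extension of $\mathbb Q$, then $D_A=M_A$.*

The last condition holds if each factor of the center of ${\rm End}(A)\otimes\mathbb Q$ is totally real or abelian over $\mathbb Q$.

**1.3.3. Examples.** By the computations of $M_A$ in [Ri] and [MZ], Conjecture 1.1.1 holds for every product of abelian varieties of the following kinds:

**(i)** those whose endomorphism algebra is an imaginary quadratic field acting with signature $(n,1)$, such as Jacobians of Picard curves without extra endomorphisms;

**(ii)** simple non-CM abelian varieties of prime dimension with endomorphism ring larger than $\mathbb Z$;

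**(iii)** fourfolds whose endomorphism algebra is an imaginary quadratic field;

**(iv)** Mumford's fourfolds.

**1.3.4. Corollary.** *Let $S$ be a K3 surface over $\overline{\mathbb Q}$. Let $W\subseteq H^2(S,\mathbb Q(1))$ be the transcendental part, and let $E$ be its field of Hodge endomorphisms. Exclude the case in which $E$ is totally real and $\dim_EW=5$. Then the de Rham–Betti and Mumford–Tate groups of $W$ have the same derived group. If $E$ is totally real or abelian over $\mathbb Q$, the two groups are equal, and all de Rham–Betti classes on all powers of $S$ are Hodge classes.*

**1.3.5. Theorem (products).** *Let $A$ be a product of abelian varieties $A_i$ of arbitrary Shimura types. If $D_{A_i}^{\rm der}=M_{A_i}^{\rm der}$ for all $i$, then $D_A^{\rm der}=M_A^{\rm der}$.*

**1.4. Earlier results.** Divisor classes on abelian and hyperkähler varieties are treated in [An1] and [BC]. Kreutz, Shen, and Vial [KSV] treat products of elliptic curves and powers of abelian surfaces with non-trivial endomorphisms. For hyperkähler varieties of known deformation type, they treat classes of codimension $2$, and all classes on all powers when the Picard corank is at most $2$. For K3 surfaces this means Picard number at least $18$.

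Ji [Ji] proves Conjecture 1.1.1 for simple fourfolds of type IV other than those of anti-Weil type, and asks about the latter. Example 1.3.3 (iii) answers this question. For CM motives see also [KO].

The $\ell$-adic counterparts of Theorems 1.3.2 and 1.3.5 are the results of Vasiu [Va] and Commelin [Co] on the Mumford–Tate conjecture.

**1.4.1. What is new.** Unlike an $\ell$-adic monodromy group, $D_A$ is not known to contain a conjugate of the Hodge cocharacter. Earlier determinations of $D_A$ therefore rest on Theorem 1.1.3, which often does not suffice. For a Picard curve, the subgroup of ${\rm GU}(2,1)$ generated by the center and a form of ${\rm SO}_3$ has the correct commutant. Theorem 1.3.1 excludes it, because it commutes with an outer automorphism of $\mathfrak{su}(2,1)$.

**1.5. On the proofs.** Let $G$ be the simply connected group with Lie algebra $\mathfrak g_1$. A Hecke correspondence for $G$ maps to a product of two varieties of de Rham frames. Since $\theta$ is a de Rham–Betti map, the image lies in a leaf of a foliation defined over a number field. If $\theta$ is not a Hodge map, this leaf is transcendental.

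Let the level be a product of $\nu$ primes. At each prime we may apply an isogeny to the first abelian variety or to the second. This gives a Galois stable set of algebraic points on one leaf, with about $2^\nu$ points per unit volume and heights $O(\nu\log\nu)$. The first quantity grows much faster than the second, and an auxiliary polynomial yields a contradiction.

This is a Schneider–Lang argument for a leaf (compare [Wa] and [Bo]). Isogenous points were used for modular transcendence in [BDGP]. The vector fields are of the kind studied by Fonseca [Fo]. To deduce Theorem 1.3.2 we use Vasiu's passage to an abelian variety with the same adjoint group, and his argument with the two half spin representations [Va].

## 2. Complements on de Rham frames

In this section $A$ is principally polarized and defined over a number field $k$, over which it has semi-abelian reduction and rational $3$-torsion. Write $V=V_A$ and $\Lambda=H_1(A(\mathbb C),\mathbb Z)$. Let $F\subset V_{\mathbb C}$ be the Hodge filtration, and let $V_k^{\rm dR}$ be de Rham homology over $k$.

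**2.1. The variety $Y$.** Let $\mathcal M/k$ be the geometrically connected moduli variety of principally polarized abelian varieties with level $3$ structure that contains $A$. Let $Y\to\mathcal M$ classify pairs $(B,\eta)$, where $\eta:V_k^{\rm dR}\to H_1^{\rm dR}(B)$ is a symplectic isomorphism that respects Hodge filtrations. It is a torsor under the stabilizer $Q$ of $F$ in ${\rm Sp}(V_k^{\rm dR})$.

Let $\mathfrak S$ be the Siegel domain of $V$ that contains $F$. Let $g\in{\rm Sp}(V_{\mathbb C})$ satisfy $gF\in\mathfrak S$. The lattice $\Lambda$, the filtration $gF$, and the frame $\eta=g$ define a point $\iota(g)\in Y(\mathbb C)$. The map $\iota$ is the quotient map by the level $3$ subgroup of ${\rm Sp}(\Lambda)$ acting on the left. Right translation by $Q$ corresponds to the algebraic action of $Q$.

The form $\eta^{-1}\nabla\eta$, where $\nabla$ is the Gauss–Manin connection, is defined over $k$. Its pull back by $\iota$ is $g^{-1}dg$. Thus each $\xi\in\mathfrak{sp}(V_k^{\rm dR})$ defines an algebraic vector field on $Y$ over $k$, with local flow $g\mapsto g\exp(t\xi)$.

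**2.2. Isogenous points.** Let $\Lambda'\subset V$ be a self-dual lattice that agrees with $\Lambda$ at $3$. It defines a point $B\in\mathcal M(\overline{\mathbb Q})$ and a quasi-isogeny $\varphi:A\to B$ that respects polarizations and level structures. Put
$$y(\Lambda'):=(B,\varphi_*)\in Y(\overline{\mathbb Q}).$$
For $\sigma\in{\rm Gal}(\overline{\mathbb Q}/k)$ we have $\sigma y(\Lambda')=y(\sigma\Lambda')$, where $\sigma$ acts on lattices through $V\otimes\mathbb A_f$. If $\gamma\in{\rm Sp}(V)$ is $3$-integral and congruent to $1$ modulo $3$, then $y(\gamma\Lambda)=\iota(\gamma^{-1})$.

**2.3. Lemma.** *Let $u$ be a regular function on an open subvariety $U$ of $Y$. There is a constant $C$ such that*
$$h\bigl(u(y(\Lambda'))\bigr)\le C\log 2N$$
*whenever $N\Lambda\subseteq\Lambda'\subseteq N^{-1}\Lambda$ and $y(\Lambda')\in U$.*

*Proof:* Let $\overline{\mathcal A}$ be a smooth toroidal compactification over $\mathbb Z$ of the moduli stack without level, with projective coarse space. Let $\mathcal G$ be its semi-abelian scheme [FC, Chs. IV and V]. The Poincaré biextension extends uniquely to $\mathcal G\times\mathcal G$. This holds in codimension $1$ by [Gr, Exp. VIII, Thm. 7.1], and then everywhere by regularity.

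A point of $\mathcal G$ thus defines an extension of $\mathcal G$ by $\mathbb G_m$. Pairs formed by a point and a splitting of the Lie algebra sequence of this extension make up a smooth group scheme. Over the abelian locus it is the universal vector extension [MM, Ch. I]. Its Lie algebra $\mathcal H$ is therefore a vector bundle that extends $H_1^{\rm dR}$. By the uniqueness of extensions of biextensions, the resulting lattices in $H_1^{\rm dR}$ over rings of integers are preserved by homomorphisms of abelian varieties.

Choose a projective $\mathbb Z$-scheme $\mathcal S$, finite over $\overline{\mathcal A}$, such that the abelian locus $\mathcal S^\circ\subset\mathcal S_{\mathbb Q}$ is finite and surjective over $\mathcal M$. Choose a very ample bundle $\mathcal L$ on $\mathcal S$, sections $t_b$ that give an embedding, and sections $s_a$ that generate $\mathcal H^\vee\otimes\mathcal L$. Let $e_j$ be a basis of $V_k^{\rm dR}$ inside the lattice of $A$. The coordinates
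$$[\,t_b(x):s_a(x)(\eta e_j)\,]\tag{1}$$
embed $\mathcal S^\circ\times_{\mathcal M}Y$ in a projective space. It suffices to bound their height at a lift $(x,\varphi_*)$ of $y(\Lambda')$.

The Faltings height of $B$ is at most $C\log2N$. The comparison of the Faltings height with Weil heights ([Fa], [FC, Ch. V, Sect. 4]) gives $h_{\mathcal L}(x)\le C\log2N$.

Since $N\varphi$ is a homomorphism, the coordinates (1) become integral sections of $x^*\mathcal L$ after multiplication by $N$. At each archimedean place, $\varphi_*e_j$ and $e_j$ have the same Hodge norm. The Hodge norm has moderate growth [Sc]. Hence $\|s_a(x)\|\le C\|t(x)\|^{-C}$, where $t$ is a fixed tuple of sections of a power of $\mathcal L$ that cuts out the boundary. By the product formula, the average of $-\log\|t(x)\|$ over the archimedean places is at most $C(h_{\mathcal L}(x)+1)$.

Summing over all places bounds the height of (1) by $C\log2N$. $\square$

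## 3. A Schwarz lemma for real points

Schwarz lemmas for dense sets of real points are classical (see [Wa, Ch. 7]). We need a version that depends only on the number of well separated points.

**3.1. Lemma.** *Let $0<\varepsilon\le1/4$. Let $f\ne0$ be holomorphic near $\Delta(10)\subset\mathbb C^d$, with $|f|\le1$ on $\Delta(10)$. Suppose that $f$ vanishes to order at least $m$ at $q$ points of $[-1,1]^d$ whose mutual distances in the maximum norm are at least $\varepsilon$. Then on $\Delta(2)$ we have*
$$\log|f|\le-c\,mq\,\varepsilon^{d-1}/\log(1/\varepsilon),$$
*where $c>0$ depends only on $d$.*

*Proof:* First let $v\le0$ be subharmonic on the disc $|t|<10$. Let $|t_0|\le2$ and $|w|\le2\varepsilon$. We claim that
$$\int_{-2}^2|v(t+w)|\,dt\le C|v(t_0)|,\qquad\int_{-2}^2|v(t+w)-v(t)|\,dt\le C|v(t_0)|\,\varepsilon\log(1/\varepsilon).\tag{2}$$

By the Riesz decomposition, $v$ is the sum of the Green potential of its Riesz measure restricted to $|t|<5$ and of a non-positive function that is harmonic for $|t|<5$. The mass of that measure is at most $C|v(t_0)|$. By Harnack's inequality, the harmonic function and its gradient are bounded by $C|v(t_0)|$ for $|t|\le3$.

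It remains to check the two bounds for $\log|t-\zeta|$, uniformly in $|\zeta|<5$. The first is clear. For the second, the integrand is at most $C\varepsilon/|t-\zeta|$ where $|t-\zeta|\ge4\varepsilon$, and the remaining interval contributes $O(\varepsilon\log(1/\varepsilon))$. This proves (2).

Now let $v=\log|f|$, and let $a\in\Delta(2)$ be a point where $v$ attains its maximum on $\Delta(2)$. For $w\in\Delta(2\varepsilon)$ we have
$$\int_{[-2,2]^d}|v(x+w)-v(x)|\,dx\le C|v(a)|\,\varepsilon\log(1/\varepsilon).\tag{3}$$
To see this, shift one coordinate at a time. Apply the second bound of (2) in that coordinate and the first bound in all the others, with the coordinates of $a$ as base points.

Let $y$ be one of the $q$ points, and let $z$ maximize $v$ on $y+\Delta(\varepsilon/2)$. For $x\in y+[-\varepsilon/4,\varepsilon/4]^d$, the ordinary Schwarz lemma gives $v(x)\le v(z)-m\log2$. Also $v(z)$ is at most the mean of $v$ on $z+\Delta(\varepsilon)$, which lies in $x+\Delta(2\varepsilon)$. Therefore
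$$m\log2\le4^d\operatorname*{mean}_{w\in\Delta(2\varepsilon)}|v(x+w)-v(x)|.$$
Integrate over these $q$ disjoint cubes and apply (3). $\square$

## 4. Algebraic points on a Hecke correspondence

We construct the points used to prove Theorem 1.3.1. Lemmas 4.4, 4.5, and 4.6 describe their arithmetic, their distribution, and the Zariski closure of the leaf through them.

**4.1. The setting.** Let $\mathfrak g_i$ be a Hodge Lie algebra of $A_i$, and let $\theta$ be as in Theorem 1.3.1. The connected group $M_{A_i}$ preserves each simple ideal of $\mathfrak g_i$, so we may assume that $\mathfrak g_i$ is $\mathbb Q$-simple. Identify both algebras with one algebra $\mathfrak g$ through $\theta$, and put $d=\dim\mathfrak g$.

Each Weil operator induces a Cartan involution of $\mathfrak g_{\mathbb R}$. If $\mathfrak g_{\mathbb R}$ is compact, both Hodge structures are therefore of type $(0,0)$ and the theorem holds. Assume that $\mathfrak g_{\mathbb R}$ is not compact.

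Let $\mathfrak p_i\subset\mathfrak g_{\mathbb C}$ be the stabilizer of the Hodge filtration $F_i$ of $A_i$. This parabolic subalgebra is $F^0$ of the $i$-th Hodge structure on $\mathfrak g$, and $F^1$ is its orthogonal for the Killing form. So we must prove that $\mathfrak p_1=\mathfrak p_2$.

After isogenies, both $A_i$ satisfy the assumptions of Section 2 over one number field $k$. We obtain $\Lambda_i$, $Y_i$, and $y_i$. Enlarge $k$ so that Theorem 1.1.2 applies over $k$.

By hypothesis, $A_1$ and $A_2$ induce the same $\overline{\mathbb Q}$-structure on $\mathfrak g_{\mathbb C}$. After enlarging $k$ again, a basis of this structure gives algebraic vector fields
$$\partial_1,\dots,\partial_d\quad\text{on }Y_1\times Y_2,$$
defined over $k$, that act diagonally on the two factors. This is the only use of the de Rham–Betti hypothesis.

Let $G/\mathbb Q$ be the simply connected group with Lie algebra $\mathfrak g$. It acts on each $V_{A_i}$. Write $\iota_i(g)\in Y_i(\mathbb C)$ for the point of Subsection 2.1, whenever it is defined for $g\in G(\mathbb C)$. Choose a compact open subgroup $K=\prod K_p$ of $G(\mathbb A_f)$ that preserves both lattices and acts trivially on them modulo $3$. By strong approximation,
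$$\Omega:=G(\mathbb Q)\backslash G(\mathbb A)/K=(G(\mathbb Q)\cap K)\backslash G(\mathbb R)$$
is connected. Let $o\in\Omega$ be the class of $1$. Each $\iota_i$ induces a map $\Omega\to Y_i(\mathbb C)$.

**4.2. The primes.** Spread $G$ out to a semisimple group scheme away from finitely many primes. Consider the large primes $p$ that split completely in a fixed splitting field of $G$. For these primes, $G_{\mathbb Z_p}$ is split and $K_p=G(\mathbb Z_p)$. Moreover, the homomorphism $M_{A_i}\to G^{\rm ad}$ maps the stabilizer of $\Lambda_i\otimes\mathbb Z_p$ into $G^{\rm ad}(\mathbb Z_p)$.

Choose a split maximal torus over $\mathbb Z_p$ and a root $\alpha$. Let $n_\alpha\in K_p$ be the standard representative of the reflection in $\alpha$. Put
$$w_p=\alpha^\vee(p)n_\alpha,\qquad K_p'=K_p\cap w_pK_pw_p^{-1}.$$
Then $w_p^2=\alpha^\vee(-1)\in K_p'$, and $w_p$ normalizes $K_p'$.

Let $T_p$ be the operator on $L^2(\Omega)$ that averages over $K_pw_pK_p/K_p$. *Its norm on the orthogonal complement of the constants tends to $0$ as $p\to\infty$.* This is the spectral gap for Hecke operators [COU]. Indeed, by strong approximation, the simple factor of $G(\mathbb Q_p)$ that contains $w_p$ fixes only the constants in $L^2(G(\mathbb Q)\backslash G(\mathbb A))$. The bound then comes from [Oh] in rank at least $2$, and from the Gelbart–Jacquet bound in rank $1$.

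Let $P$ consist of the first $\nu$ of these primes for which the norm is at most $1/2$. Put $N=\prod_{p\in P}p$. By Chebotarev's theorem,
$$\log N=O(\nu\log\nu).\tag{4}$$
From now on $\nu$ is large, and $C,c$ denote positive constants independent of $\nu$.

**4.3. The correspondence.** Let $K'$ be obtained from $K$ by replacing $K_p$ with $K_p'$ for $p\in P$. Put $\delta=[K:K']\le N^C$ and $\Omega'=G(\mathbb Q)\backslash G(\mathbb A)/K'$. The space $\Omega'$ is also connected. For $I\subseteq P$ put $w_I=\prod_{p\in I}w_p$ and define
$$\pi_I:\Omega'\to\Omega,\qquad x\mapsto xw_IK.$$

A left invariant Riemannian metric on $G(\mathbb R)$ descends to $\Omega$ and $\Omega'$. Each $\pi_I$ is a Riemannian covering of degree $\delta$ that commutes with the right action of $G(\mathbb R)$. We normalize both volumes to be $1$. Define
$$\Psi=(\iota_1\pi_\emptyset,\iota_2\pi_P):\Omega'\to(Y_1\times Y_2)(\mathbb C),\qquad X=\coprod_{I\subseteq P}\pi_I^{-1}(o).$$
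We regard $X$ as a family of $2^\nu\delta\le N^C$ points of $\Omega'$, repetitions allowed. Let $\mu$ be its uniform probability measure.

**4.4. Lemma.** *For $x\in X$ we have $\Psi(x)=(y_1(\Lambda_1'),y_2(\Lambda_2'))$, with $N^C\Lambda_i\subseteq\Lambda_i'\subseteq N^{-C}\Lambda_i$. There is an action of ${\rm Gal}(\overline{\mathbb Q}/k)$ on $X$ for which $\Psi$ is equivariant.*

*Proof:* The fibre $\pi_I^{-1}(o)$ consists of the classes of $(1_\infty,\kappa w_I^{-1})$ with $\kappa\in K/K'$. The rule $\kappa\mapsto b=(\kappa_pw_pK_p)_p$ identifies it with $\prod_{p\in P}K_pw_pK_p/K_p$. Let $b_I$ be the part of $b$ at the primes of $I$. Strong approximation and Subsection 2.2 give
$$\Psi(I,b)=\bigl(y_1(b_I\Lambda_1),\ y_2(b_{P\setminus I}\Lambda_2)\bigr).$$
The weights of $\alpha^\vee$ on $V_{A_i}$ are bounded independently of $p$. This gives the first assertion.

The group $G^{\rm ad}(\mathbb Z_p)$ is generated by the image of $K_p$ and the integral points of the adjoint maximal torus. The latter fix $\alpha^\vee(p)$. Hence $G^{\rm ad}(\mathbb Z_p)$ acts by conjugation on $K_pw_pK_p/K_p$. Let a Galois element act on $b_p$ through its image in $M_{A_1}(\mathbb Q_p)$ if $p\in I$, and through its image in $M_{A_2}(\mathbb Q_p)$ otherwise. Equivariance follows from Subsection 2.2. $\square$

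**4.5. Lemma.** *Fix $r>0$ and put $\varepsilon=(9/10)^{\nu/d}$. For large $\nu$ the following hold.*

**(a)** *If $X'\subseteq X$ and $E$ is its $\varepsilon$-neighborhood in $\Omega'$, then $\mu(X')\le2\,{\rm vol}(E)^{1/2}$.*

**(b)** *Let $X_0$ be the set of $x\in X$ for which both $\pi_\emptyset x$ and $\pi_Px$ are at distance less than $2r$ from $o$. Then $\mu(X_0)\ge c$.*

*Proof:* For $\phi\in L^2(\Omega)$ of mean zero we have
$$|\langle\phi\circ\pi_I,\phi\circ\pi_J\rangle|=\Bigl|\Bigl\langle\prod_{p\in I\triangle J}T_p\,\phi,\phi\Bigr\rangle\Bigr|\le2^{-|I\triangle J|}\|\phi\|^2.\tag{5}$$

Let $\phi_\varepsilon$ be the characteristic function of the ball $B(o,\varepsilon)$, scaled to have integral $1$. Put $f=2^{-\nu}\sum_I\phi_\varepsilon\circ\pi_I$. Thus $f$ is the $\mu$-average of the similarly scaled characteristic functions of the balls $B(x,\varepsilon)$, for $x\in X$. Applying (5) to $\phi_\varepsilon-1$ gives
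$$\|f-1\|^2\le(3/4)^\nu\|\phi_\varepsilon\|^2\le C(5/6)^\nu.$$
Since $\mu(X')\le\int_Ef$, the Cauchy–Schwarz inequality gives (a).

Let $v$ be the volume of $B(o,r)$, and let $E_0=\pi_\emptyset^{-1}B(o,r)\cap\pi_P^{-1}B(o,r)$. By (5), ${\rm vol}(E_0)\ge v^2-2^{-\nu}$. For $\varepsilon<r$ we obtain
$$\mu(X_0)\ge\int_{E_0}f\ge v^2-2^{-\nu}-\|f-1\|.$$
This gives (b). $\square$

Choose $\gamma\in G(\mathbb Q)$ with $\gamma w_P\in K$. The lift of $\Psi$ to $G(\mathbb R)$ is $g\mapsto(\iota_1(g),\iota_2(\gamma g))$. This formula is holomorphic on a connected neighborhood $\mathcal O$ of $G(\mathbb R)$ in $G(\mathbb C)$. Let $Z$ be the Zariski closure over $\mathbb C$ of the image of $\mathcal O$. It is irreducible, and the image of every non-empty open subset of $\mathcal O$ is Zariski dense in it.

**4.6. Lemma.** *If $\mathfrak p_1\ne\mathfrak p_2$, then $\dim Z\ge d+1$.*

*Proof:* Each $\iota_i$ is an immersion, so $\dim Z\ge d$. Suppose that equality holds. Let $Z_1$ be the closure of the projection of $Z$ to $Y_1$. It also has dimension $d$. So $Z\to Z_1$ is finite étale over a dense open subset $Z_1^\circ$. Choose $g\in\mathcal O$ with $\iota_1(g)\in Z_1^\circ$.

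Let $\xi\in\mathfrak p_1$ be nilpotent. Since $Q$ acts algebraically, $t\mapsto\iota_1(g\exp t\xi)$ is a morphism $\mathbb A^1\to Z_1$. Pulling back $Z$ gives a finite étale cover of the complement of a finite subset of $\mathbb A^1$, together with a morphism from this cover to $Y_2$. One branch of its period map near $t=0$ is
$$t\longmapsto\gamma g\exp(t\xi)F_2.$$
By analytic continuation, this map takes values in the Siegel domain for all but finitely many $t$. That domain is bounded, so the map is constant. Hence $\xi\in\mathfrak p_2$.

Thus $\mathfrak p_2$ contains the nilradical of every Borel subalgebra of $\mathfrak p_1$. Being parabolic, it contains these Borel subalgebras. Therefore $\mathfrak p_1\subseteq\mathfrak p_2$, and equality follows by symmetry. $\square$

## 5. The proof of Theorem 1.3.1

We keep the notations of Section 4 and assume that $\mathfrak p_1\ne\mathfrak p_2$. We will reach a contradiction for large $\nu$.

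**5.1. Charts.** Choose affine neighborhoods $U_i\subseteq Y_i$ of $\iota_i(1)$ over $k$, and put $U=U_1\times U_2$. Let $u_1,\dots,u_e$ be generators of $k[U]$, each taken from $k[U_1]$ or $k[U_2]$. Express each $\partial_ju_l$ as a polynomial in them.

Identify $\mathfrak g_{\mathbb R}$ with $\mathbb R^d$. Scale this identification so that $\exp$ is biholomorphic near $\Delta(10)$, and so that $\iota_i(\exp z\exp z')$ is defined and lies in $U_i(\mathbb C)$ for all $z,z'\in\Delta(10)$. Fix $r$ such that the ball $B(1,4r)$ of $G(\mathbb R)$ lies in $\exp([-1,1]^d)$. These choices do not depend on $\nu$.

Write each $x\in X_0$ as
$$x=s\exp z,\qquad s\in\pi_\emptyset^{-1}(o),\quad{\rm dist}(x,s)<2r,\quad z\in[-1,1]^d.$$
Call $s$ the *sheet* of $x$ and $z$ its *coordinate*. We have $\pi_Ps=o\,g_s$ for some $g_s\in B(1,4r)$. The holomorphic map
$$\Psi_s(z)=\bigl(\iota_1(\exp z),\iota_2(g_s\exp z)\bigr)$$
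sends $\Delta(10)$ into a fixed compact subset of $U(\mathbb C)$. It equals $\Psi(s\exp z)$ for real $z$. Under $\Psi_s$, the $\partial_j$ correspond to holomorphic vector fields on $\Delta(10)$ that do not depend on $s$ or $\nu$.

**5.2. The auxiliary polynomial.** Let $X_U=\{x\in X:\Psi(x)\in U\}$. It is Galois stable and contains $X_0$. Lemmas 2.3 and 4.4 give $h(u_l(\Psi x))\le C\log N$ on $X_U$.

By Lemma 4.6, we may number the coordinates so that $u_1,\dots,u_{d+1}$ are algebraically independent on $Z\cap U$. Put $T=2|X|$, so that $\log T\le C\log N$. Consider the $T^{d+1}$ monomials in these $d+1$ coordinates with all partial degrees less than $T$.

Write $\partial^\alpha=\partial_1^{\alpha_1}\cdots\partial_d^{\alpha_d}$, and let $|\alpha|=t$. Applying $\partial^\alpha$ to one of the monomials gives a polynomial of degree at most $C(T+t)$. Its coefficients have a common denominator that is the $t$-th power of a fixed integer. At each archimedean place, the sum of their absolute values is at most $(C(T+t))^t$. Hence the vector of the values of all these polynomials at $\Psi(x)$ has height at most
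$$C(T+t)\bigl(\log N+\log(T+t)\bigr).\tag{6}$$

We seek a linear combination $R$ of the monomials such that
$$\partial^\alpha R(\Psi x)=0\qquad(x\in X_U,\ |\alpha|<T).$$
This is a Galois stable system of at most $|X|T^d=T^{d+1}/2$ linear equations. Its solution space is defined over $k$ and has dimension at least $T^{d+1}/2$. By (6), its height is at most $CT^{d+2}\log N$. Siegel's lemma [BV] gives a non-zero solution $R$ over $k$, with one coefficient equal to $1$, such that
$$h(R)\le CT\log N.\tag{7}$$

**5.3. Orders of vanishing.** For $x\in X_U$, let $m(x)$ be the least $|\alpha|$ with $\partial^\alpha R(\Psi x)\ne0$. This is the order of vanishing of $R$ along the leaf at $\Psi(x)$. It is finite, because $R$ does not vanish on $Z\cap U$. It is constant on Galois orbits.

We use Gabrielov's estimate [Ga]. It says that a polynomial of degree at most $b$ on $\mathbb C^e$, restricted to a trajectory of a polynomial vector field through a non-singular point, either vanishes identically or has order at most $Cb^{2e}$ there. Here $C$ depends only on $e$ and on the degree of the vector field. Applied to a generic linear combination of the $\partial_j$, it gives
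$$T\le m(x)\le CT^{2e}.$$

This range is covered by $O(\log N)$ dyadic intervals. By Lemma 4.5 (b), there is $m\ge T$ with $\log m\le C\log N$ such that
$$X_1:=\{x\in X_0:m\le m(x)<2m\}$$
satisfies $\mu(X_1)\ge c/\log N$.

**5.4. The upper bound.** Call a sheet $s$ *rich* if the coordinates of the points of $X_1$ on it include at least $\varepsilon^{1/2-d}$ points at mutual distances at least $\varepsilon$.

On any other sheet, the $\varepsilon$-neighborhood of the points of $X_1$ has volume at most $C\varepsilon^{1/2}/\delta$. There are at most $\delta$ sheets. By Lemma 4.5 (a), the points of $X_1$ on sheets that are not rich have total measure at most $C\varepsilon^{1/4}$. Let $X_2$ be the set of points of $X_1$ on rich sheets. By (4), for large $\nu$ we have
$$\mu(X_2)\ge c/\log N.\tag{8}$$

By (7), $\log|R\circ\Psi_s|\le CT\log N$ on $\Delta(10)$. If $s$ is rich, Lemma 3.1 gives
$$\log|R\circ\Psi_s|\le CT\log N-c\,m\,\varepsilon^{-1/2}/\log(1/\varepsilon)\quad\text{on }\Delta(2).$$
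By Cauchy's inequalities, applying fewer than $2m$ of the fields $\partial_j$ multiplies the bound on $\Delta(1)$ by at most $(Cm)^{2m}\le\exp(Cm\log N)$. Using (4) again, for large $\nu$ we obtain
$$\log|\partial^\alpha R(\Psi x)|\le-m\,\varepsilon^{-1/3}\qquad(x\in X_2,\ |\alpha|<2m).\tag{9}$$

**5.5. The lower bound.** Let $O$ be a Galois orbit in $X$ that meets $X_2$. Choose $\alpha$ with $|\alpha|<2m$ such that $\beta_x:=\partial^\alpha R(\Psi x)$ is non-zero at one point of $O$. As $x$ runs through $O$, the number $\beta_x$ runs through the $k$-conjugates of that value, each equally often.

By (6) and (7), $h(\beta_x)\le Cm\log N$. The product formula gives
$$\frac1{|O|}\sum_{x\in O}\log^+\frac1{|\beta_x|}\le[k:\mathbb Q]\,h(\beta_x)\le Cm\log N.$$
Sum over these orbits with the weights $\mu(O)$, and use (8) and (9). We get
$$\varepsilon^{-1/3}\le C(\log N)^2.$$
The left side grows exponentially in $\nu$. By (4), the right side grows polynomially. This contradiction proves Theorem 1.3.1. $\square$

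## 6. Irreducible subgroups

We collect the facts about complex Lie algebras needed in Section 7.

**6.1. Kostant's criterion.** Let $\mathfrak k\subseteq\mathfrak{so}(m)=\bigwedge^2\mathbb R^m$ be a non-zero subalgebra that acts irreducibly. Let $\xi_j$ be an orthonormal basis for an invariant inner product on $\mathfrak k$. If the invariant $4$-form $\sum\xi_j\wedge\xi_j$ vanishes, then $\mathbb R^m$ is the isotropy representation of a compact, simply connected symmetric space with isotropy algebra $\mathfrak k$ (see [MS]). By Cartan's theorem, the real cohomology of this space is $(\bigwedge\mathbb R^m)^{\mathfrak k}$.

**6.2. Lemma.** *Let $\mathfrak h$ be a proper semisimple subalgebra of a complex simple Lie algebra $\mathfrak s$.*

**(a)** *Let $\mathfrak s=\mathfrak{sl}_m$, with $m$ a prime or $4$. If $\mathfrak h$ is irreducible on $\mathbb C^m$, then a non-trivial automorphism of $\mathfrak s$ fixes $\mathfrak h$ pointwise.*

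**(b)** *The same conclusion holds for every $m$ if $\mathfrak h$ is irreducible on all $\bigwedge^i\mathbb C^m$.*

**(c)** *The same conclusion holds if $\mathfrak s=\mathfrak{so}_8$ and $\mathfrak h$ is irreducible on an $8$ dimensional representation of $\mathfrak s$.*

**(d)** *Let $\mathfrak s=\mathfrak{so}_m$, with $m\ge7$. If $m$ is odd, the spin representation is reducible under $\mathfrak h$. If $m$ is even, the two half spin representations do not restrict to non-isomorphic irreducible representations of $\mathfrak h$.*

*Proof:* In (a) and (b) we have $m\ge3$, since $\mathfrak h$ is proper. It suffices to show that $\mathfrak h$ preserves a non-degenerate bilinear form. Minus the adjoint for this form is then the required automorphism.

For (a) with $m$ prime, the proper irreducible subalgebras are $\mathfrak{so}_m$, the principal $\mathfrak{sl}_2$, and $\mathfrak g_2$ for $m=7$ (Gabber; see [Ka, Thm. 1.6]). For $m=4$ they are $\mathfrak{sp}_4$, $\mathfrak{so}_4$, and the principal $\mathfrak{sl}_2$. Each preserves such a form.

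For (b), let $\mathfrak h_c\subset\mathfrak{su}(m)$ be a compact form, and let $\mathfrak k=\mathfrak h_c\oplus\mathfrak u(1)$ act on $\mathbb R^{2m}$. Its complexified invariants in the exterior algebra are $\bigoplus_i{\rm End}_{\mathfrak h}(\bigwedge^i\mathbb C^m)$. They are therefore spanned by the powers of the Kähler form $\omega$.

Thus the $4$-form of $\mathfrak h_c$ is $a\omega^2$. Elements of $\mathfrak h_c$ are primitive real $(1,1)$-forms, so multiplication by $\omega^{m-2}$ shows that $a<0$. A suitable inner product on $\mathfrak u(1)$ therefore makes the $4$-form of $\mathfrak k$ vanish. Subsection 6.1 gives an irreducible compact hermitian symmetric space whose even Betti numbers are all $1$. By Cartan's list it is a projective space or a quadric. Since $\mathfrak h$ is proper, $\mathfrak h=\mathfrak{so}_m$.

For (c), a proper irreducible subalgebra of $\mathfrak{so}_8$ is $\mathfrak{spin}_7$, or the adjoint $\mathfrak{sl}_3$, or is contained in $\mathfrak{sp}_2\oplus\mathfrak{sp}_4$. Triality carries $\mathfrak{spin}_7$ and $\mathfrak{sp}_2\oplus\mathfrak{sp}_4$ to $\mathfrak{so}_7$ and $\mathfrak{so}_3\oplus\mathfrak{so}_5$, which are fixed by involutions. The adjoint $\mathfrak{sl}_3$ is fixed by an automorphism of order $3$.

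For (d), suppose the contrary. The endomorphisms of the spin module form $\bigwedge^{\rm even}\mathbb C^m$ for $m$ odd. Those of the sum of the two half spin modules form $\bigwedge\mathbb C^m$ for $m$ even. By Schur's lemma and the Hodge star, $\mathfrak h$ has no invariants in $\bigwedge^i\mathbb C^m$ for $0<i<m$.

A compact form of $\mathfrak h$ is then irreducible on $\mathbb R^m$, because an invariant subspace has an invariant volume form. Its $4$-form vanishes. Subsection 6.1 gives a simply connected symmetric space that is a real cohomology $m$-sphere. By Kostant's classification (see [Wo]), it is a sphere or ${\rm SU}(3)/{\rm SO}(3)$. As $m\ge7$, it is a sphere. So $\mathfrak h=\mathfrak{so}_m$, a contradiction. $\square$

## 7. The proof of the Main Theorem

Proposition 7.1 reduces the statement on derived groups to one simple factor at a time. Theorem 7.3 treats these factors, and Proposition 7.4 treats the abelianization.

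Let $\overline D$ be the image of $D_A$ in $M_A^{\rm ad}$. By Theorem 1.1.3, the center of $D_A$ lies in that of $M_A$, so $\overline D$ is semisimple. Choose a totally real Galois number field $L$ such that
$$M_{A,L}^{\rm ad}=\prod_aG_a,$$
where the $G_a$ are absolutely simple and those of type $D_4$ are inner forms of split groups. This is possible because complex conjugation preserves each component of the Dynkin diagram and acts on it by the opposition involution [De1, Sect. 2.3], which is trivial for $D_4$.

**7.1. Proposition.** **(a)** *If an isomorphism $\theta:{\rm Lie}\,G_a\to{\rm Lie}\,G_b$ of Lie algebras over $L$ commutes with $\overline D_L$, then $a=b$ and $\theta$ is the identity.*

**(b)** *If $\overline D_L$ surjects onto each $G_a$, then $D_A^{\rm der}=M_A^{\rm der}$.*

*Proof:* The Hodge structure $V_A\otimes L$ belongs to a power of $A$. Since $L$ is totally real, it is polarized by ${\rm Tr}_{L/\mathbb Q}\circ\psi_L$. Each ${\rm Lie}\,G_a$, viewed over $\mathbb Q$, is a Hodge Lie algebra of this power.

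The map $\theta$ commutes with $D_A$, so it is a de Rham–Betti map. By Theorem 1.3.1 it commutes with $M_A$. The group $G_a$ acts absolutely irreducibly on its own Lie algebra and trivially on the others. Hence $a=b$, and $\theta$ is a scalar. A scalar Lie automorphism is the identity. This proves (a).

In (b), exactly one simple ideal of ${\rm Lie}\,\overline D_L$ maps isomorphically onto each ${\rm Lie}\,G_a$. By (a), different indices give different ideals. Thus $\overline D=M_A^{\rm ad}$. $\square$

**7.2. Auxiliary abelian varieties.** Fix $a$. Put $\mathfrak s={\rm Lie}(G_a)_{\mathbb C}$, and let $\mathfrak h\subseteq\mathfrak s$ be the image of ${\rm Lie}\,\overline D_{\mathbb C}$.

Let $B$ be an abelian variety over $\overline{\mathbb Q}$ such that $M_{A\times B}\to M_A$ induces an isomorphism of adjoint groups. Suppose that a simple $\mathfrak s$-module $W$ occurs in $V_{B,\mathbb C}$, with the other simple factors acting trivially. Then $W$ *is irreducible under* $\mathfrak h$. Indeed, we can choose a copy of $W$ that is stable under $M_{A\times B}$. By Theorem 1.1.3 it is irreducible under $D_{A\times B}$, and hence under its derived group. Finally, $D_{A\times B}$ surjects onto $D_A$.

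Vasiu [Va, Subsubsect. 5.4.2 and Prop. 5.10], building on [De1, Prop. 2.3.10], constructs such a $B$ for which $V_{B,\mathbb C}$ contains the following modules:

- for type $A_n$, the standard module or its dual;
- for type $B_n$, the spin module;
- for either type $D_4$, a module of dimension $8$;
- for type $D_n^{\mathbb R}$, both half spin modules, with the connected center of $M_B$ acting on them by the same character.

**7.2.1. Lemma.** *If $G_a$ comes from a factor of ball type, then $\mathfrak h$ is irreducible on every exterior power of the standard module.*

*Proof:* Let $B$ be as above. Take an exterior power of a constituent of $V_{B,\mathbb C}$ on which $\mathfrak s$ acts by the standard module or its dual. This representation of $M_B$ has a model $W$ over a CM field $E$, because endomorphism algebras of polarizable Hodge structures are split by CM fields. We view $W$ as a rational Hodge structure with an action of $E$.

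For each $\sigma:E\to\mathbb C$, the component $W_\sigma$ is an exterior power for a single real factor, which is compact or ${\rm PU}(n,1)$. It therefore has one Hodge type or two adjacent ones. So there is a Hodge structure $\chi$ of rank $1$ over $E$ such that $W\otimes_E\chi$ has type $\{(-1,0),(0,-1)\}$. One chooses the type of $\chi$ at one embedding of each conjugate pair, and conjugation determines the other.

This polarizable Hodge structure is $V_{B'}$ for a complex abelian variety $B'$. It lies in the tensor category generated by $V_B$ and CM abelian varieties. By Theorem 1.1.2, every conjugate of $B'$ under ${\rm Aut}(\mathbb C/\overline{\mathbb Q})$ is isogenous to $B'$. Its moduli point thus has a countable orbit, so $B'$ is defined over $\overline{\mathbb Q}$. Adding CM factors does not change the adjoint group, so Subsection 7.2 applies to $B'$. $\square$

**7.3. Theorem.** *If $G_a$ comes from a factor listed in Theorem 1.3.2, then $\overline D_L$ surjects onto $G_a$.*

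*Proof:* Suppose that $\mathfrak h\ne\mathfrak s$.

In case 1.3.2 (c), Subsection 7.2 contradicts Lemma 6.2 (d).

In case 1.3.2 (d), both half spin modules are irreducible under $\mathfrak h$. By Lemma 6.2 (d) they are isomorphic under $\mathfrak h$. Their copies in $V_{B,\mathbb C}$ have the same character of the connected center, so they are isomorphic under $D_B$. They are not isomorphic under $M_B$. This contradicts Theorem 1.1.3.

In the cases (a), (b), and (e), let $\Sigma$ be the group of automorphisms of $\mathfrak s$ that fix $\mathfrak h$ pointwise. It is non-trivial by Subsection 7.2, Lemma 7.2.1, and Lemma 6.2. Since $\mathfrak h$ is irreducible on a non-trivial $\mathfrak s$-module, Schur's lemma shows that $\Sigma$ contains no non-trivial inner automorphism. So $\Sigma$ embeds in the outer automorphism group of $\mathfrak s$.

The group $\Sigma$ is defined over $L$. The Galois group of $L$ acts trivially on the outer automorphism group: that group has order at most $2$ in type $A_n$, and $G_a$ is an inner form in type $D_4$. Hence every element of $\Sigma$ is defined over $L$. This contradicts Proposition 7.1 (a). $\square$

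The next statement uses only Theorem 1.1.3, and we claim no novelty for it.

**7.4. Proposition.** *If $M_A^{\rm ab}$ splits over an abelian extension of $\mathbb Q$, then $D_A$ surjects onto $M_A^{\rm ab}$.*

*Proof:* Let $E$ be a cyclotomic CM field that splits $M_A^{\rm ab}$, and put $\Gamma={\rm Gal}(E/\mathbb Q)$. Let $B$ be a product of abelian varieties of all CM types of $E$. Then $M_B$ is the Serre torus of $E$. Its characters are the functions $f:\Gamma\to\mathbb Z$ for which $f(\sigma)+f(\bar\sigma)$ is constant. The torus $M_A^{\rm ab}$ is a quotient of $M_B$, compatibly with Hodge structures. By Theorem 1.1.2 for $A\times B$, it suffices to prove that $D_B=M_B$.

Let $\mathcal R$ be the module of characters that are trivial on $D_B$. It is Galois stable and saturated. It contains no non-zero constant, since $\pi$ is transcendental. If $\mathcal R\ne0$, then $\mathcal R\otimes\mathbb Q$ contains the rational isotypic component of an odd character $\chi$ of $\Gamma$.

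Let $n$ be the order of $\chi$, and let $x$ generate its image. Regard
$$\prod_{p\mid n}(1-x^{n/p})\in\mathbb Z[\langle x\rangle]$$
as a function on $\langle x\rangle$, and let $f$ be its pull back to $\Gamma$. Then $f$ is non-zero and takes values in $\{0,\pm1\}$. Every non-faithful character of $\langle x\rangle$ kills the product, so $f$ lies in the component of $\chi$. Thus $f$ is odd and belongs to $\mathcal R$.

Such a function is the difference of the characteristic functions of two CM types. Two distinct weights of $M_B$ on $V_{B,\mathbb C}$ therefore agree on $D_B$. This contradicts Theorem 1.1.3. $\square$

**7.5. Proofs of 1.3.2, 1.3.4, and 1.3.5.** Theorem 7.3 and Proposition 7.1 (b) give the first assertion of Theorem 1.3.2. Proposition 7.4 gives the second.

In Theorem 1.3.5, each $G_a$ is a simple factor of some $M_{A_i,L}^{\rm ad}$, and $D_A$ surjects onto $D_{A_i}$. So Proposition 7.1 (b) applies.

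For Corollary 1.3.4, let $A$ be the Kuga–Satake variety of $W$. It is defined over $\overline{\mathbb Q}$, and the Kuga–Satake correspondence is absolute Hodge [An2]. Hence the two groups of $W$ are the images of $D_A$ and $M_A$. The kernel of the map from $M_A$ consists of the homotheties.

Put $m=\dim_EW$. By [Za], if $E$ is a CM field, the Mumford–Tate group of $W$ is the unitary group of $W$ over $E$. It is a torus or has ball type, and its abelianization splits over the Galois closure of $E$.

If $E$ is totally real, then $m\ge3$ and the group is the special orthogonal group of $W$ over $E$. Its simple factors have type $A_1$ for $m=3,4$ and type $A_3$ for $m=6$. For $m\ge7$ they have one of the types 1.3.2 (c), (d), (e). Theorem 1.3.2 now gives the assertions on groups. The complement of $W$ in the cohomology of $S$ is spanned by algebraic classes, which gives the assertion on powers. $\square$

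**7.6. Cases that remain open.** We do not prove Conjecture 1.1.1 in general. Two kinds of cases are left.

**(a)** Some irreducible subalgebras are fixed by no non-trivial automorphism, and Theorem 1.3.1 does not detect them. The smallest is the principal $\mathfrak{sl}_2$ in $\mathfrak{sp}_4=\mathfrak{so}_5$. This is why the types $C_n$ with $n\ge2$ are absent from Theorem 1.3.2. It also accounts for the exception in Corollary 1.3.4, which can occur only for Picard numbers $2$, $7$, $12$, and $17$.

**(b)** We do not determine the image of $D_A$ in $M_A^{\rm ab}$ when this torus has a non-abelian splitting field. For the types of Theorem 1.3.2, what remains is Conjecture 1.1.1 for CM abelian varieties.

## References

[An1] Y. André, *Une introduction aux motifs*, Panoramas et Synthèses **17**, Soc. Math. France, 2004.

[An2] Y. André, *On the Shafarevich and Tate conjectures for hyperkähler varieties*, Math. Ann. **305** (1996), 205–248.

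[BDGP] K. Barré-Sirieix, G. Diaz, F. Gramain, and G. Philibert, *Une preuve de la conjecture de Mahler–Manin*, Invent. Math. **124** (1996), 1–9.

[BV] E. Bombieri and J. Vaaler, *On Siegel's lemma*, Invent. Math. **73** (1983), 11–32.

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS **93** (2001), 161–221.

[BC] J.-B. Bost and F. Charles, *Some remarks concerning the Grothendieck period conjecture*, J. reine angew. Math. **714** (2016), 175–208.

[COU] L. Clozel, H. Oh, and E. Ullmo, *Hecke operators and equidistribution of Hecke points*, Invent. Math. **144** (2001), 327–351.

[Co] J. Commelin, *The Mumford–Tate conjecture for products of abelian varieties*, Algebr. Geom. **6** (2019), 650–677.

[De1] P. Deligne, *Variétés de Shimura: interprétation modulaire, et techniques de construction de modèles canoniques*, Proc. Sympos. Pure Math. **33**, Part 2 (1979), 247–289.

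[De2] P. Deligne, *Hodge cycles on abelian varieties*, Lecture Notes in Math. **900** (1982), 9–100.

[Fa] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. **73** (1983), 349–366.

[FC] G. Faltings and C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.

[Fo] T. J. Fonseca, *Higher Ramanujan equations and periods of abelian varieties*, Mem. Amer. Math. Soc. **281** (2023).

[Ga] A. Gabrielov, *Multiplicity of a zero of an analytic function on a trajectory of a vector field*, The Arnoldfest, Fields Inst. Commun. **24** (1999), 191–200.

[Gr] A. Grothendieck, *Groupes de monodromie en géométrie algébrique (SGA 7 I)*, Lecture Notes in Math. **288**, 1972.

[Ji] Z. Ji, *De Rham–Betti groups of type IV abelian varieties*, arXiv:2511.01072; see also *De Rham–Betti groups of type IV abelian fourfolds*, arXiv:2607.23171.

[KO] B. Kahn and N. Otsubo, *Periods and CM motives of abelian type*, arXiv:2611.13723.

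[Ka] N. Katz, *Exponential sums and differential equations*, Ann. of Math. Studies **124**, 1990.

[KSV] T. Kreutz, M. Shen, and C. Vial, *De Rham–Betti classes with coefficients*, arXiv:2206.08618.

[MM] B. Mazur and W. Messing, *Universal extensions and one dimensional crystalline cohomology*, Lecture Notes in Math. **370**, 1974.

[MZ] B. Moonen and Yu. Zarhin, *Hodge classes and Tate classes on simple abelian fourfolds*, Duke Math. J. **77** (1995), 553–581.

[MS] A. Moroianu and U. Semmelmann, *Invariant four-forms and symmetric pairs*, Ann. Global Anal. Geom. **43** (2013), 107–121.

[Oh] H. Oh, *Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants*, Duke Math. J. **113** (2002), 133–192.

[Ri] K. Ribet, *Hodge classes on certain types of abelian varieties*, Amer. J. Math. **105** (1983), 523–538.

[Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. **22** (1973), 211–319.

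[Va] A. Vasiu, *Some cases of the Mumford–Tate conjecture and Shimura varieties*, Indiana Univ. Math. J. **57** (2008), 1–75.

[Wa] M. Waldschmidt, *Nombres transcendants et groupes algébriques*, Astérisque **69–70**, 1979.

[Wo] J. A. Wolf, *Symmetric spaces which are real cohomology spheres*, J. Differential Geom. **3** (1969), 59–68.

[Wu] G. Wüstholz, *Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen*, Ann. of Math. **129** (1989), 501–517.

[Za] Yu. Zarhin, *Hodge groups of K3 surfaces*, J. reine angew. Math. **341** (1983), 193–220.
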